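\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,mathtools,mathrsfs}
\usepackage[margin=2.1cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\DeclarePairedDelimiter\norm\lVert\rVert
\DeclareMathOperator\dvg{div}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\diag{diag}
\newcommand\R{\mathbb{R}}
\newcommand\D{\mathbb{D}}
\newcommand\M{\mathbb{M}}
\newcommand\cL{\mathcal{L}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\sS{\mathsf{S}}
\newcommand\fc{\mathfrak{c}}
\newcommand\dpt{\partial_t}
\newcommand\ep{\varepsilon}
\newcommand\ov{\overline}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[Blow-up with bounded density]{Blow-up with bounded density for the compressible Navier--Stokes equations with density-dependent viscosity}
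\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the unforced barotropic Navier--Stokes equations in $\R^2$, with viscosities $\mu=\rho^\vartheta$ and $\lambda=b\rho^\vartheta$, where $-1<b<2(\vartheta-1)$, and with any smooth pressure law. We construct strong solutions that become singular in finite time, although the density stays arbitrarily close to a positive constant and the velocity stays bounded. The initial density is of class $W^{1,p}$ for some $p>2$ and is smooth outside one point, where a discontinuity forms. Thus the continuation criterion in terms of density bounds, which goes back to a suggestion of Nash and holds for constant viscosity, fails for strong solutions when the viscosity depends on the density.
\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{Presentation of the model}
A barotropic viscous fluid filling the plane is governed by
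\begin{equation}\label{NS}
\begin{cases}
\dpt\rho+\dvg(\rho u)=0,\\
\dpt(\rho u)+\dvg(\rho u\otimes u)+\nabla P(\rho)=\dvg(2\mu(\rho)\D u)+\nabla(\lambda(\rho)\dvg u).
\end{cases}
\end{equation}
Here $\rho>0$ is the density, $u$ is the velocity, and $\D u$ is the symmetric part of the matrix $\nabla u=(\partial_ju^i)_{ij}$. A dot denotes the material derivative $\dpt+u\cdot\nabla$. The pressure $P$ is any smooth function on $(0,\infty)$, and
\begin{equation}\label{laws}
\mu(\rho)=\rho^\vartheta,\qquad\lambda(\rho)=b\rho^\vartheta,\qquad-1<b<2(\vartheta-1).
\end{equation}
The first inequality says that the bulk viscosity $\mu+\lambda$ is positive. The second says that $\lambda$ lies below the Bresch--Desjardins value $2(\rho\mu'-\mu)$. Examples are $\lambda=0$ with $\vartheta>1$, and $\lambda=-\frac23\mu$ with $\vartheta>\frac23$.

Let $p>2$. We call $(\rho,u)$ a \emph{strong solution} on $[0,T)$ if, on each interval $[0,T']$ with $T'<T$, the density has a positive lower bound and
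\[
\rho-1\in L^\infty_t(H^1\cap W^{1,p}),\qquad u\in L^\infty_tH^1\cap L^2_t(H^2\cap W^{2,p}),\qquad\dpt u\in L^2_t(L^2\cap L^p).
\]
We address the following question. \emph{Can a strong solution be continued as long as its density stays in a compact subset of $(0,\infty)$?}

\subsection{Review of known results}
Nash \cite{Nash} proposed to prove that viscous compressible flows remain regular unless a gross singularity, such as an infinite density or temperature, appears. For constant viscosities this has largely been carried out. In two dimensions, after the work of Desjardins \cite{Des}, Sun and Zhang \cite{SZ} proved that a strong solution with density in $W^{1,p}$ continues as long as the density is bounded. In three dimensions the same criterion was obtained by Huang, Li and Xin \cite{HLX} and by Sun, Wang and Zhang \cite{SWZ}, under a restriction on $\lambda/\mu$. Feireisl, Wen and Zhu \cite{FWZ} treated heat-conducting fluids. If $\mu$ is constant and $\lambda$ is a large enough power of $\rho$, planar strong solutions are even global \cite{VK,HL}.

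These results use that the shear viscosity is constant. The effective flux and the vorticity then solve elliptic equations in which $\nabla\rho$ does not appear. This structure is lost when $\mu$ depends on $\rho$. Local strong solutions still exist, see for instance \cite{Dan}. Zodji \cite{Zod} constructed local solutions with piecewise H\"older density when the viscosity fluctuation is small. His continuation criterion involves H\"older norms of the pressure and of the viscosities. Under the Bresch--Desjardins relation \cite{BD}, an additional entropy yields global weak solutions \cite{BVY}. For large radial solutions we refer to the recent work \cite{CZZ}.

The singularities known to us for \eqref{NS} involve either vacuum, as in Xin \cite{Xin}, or an unbounded density. The latter is the case for the implosions of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, and for those of Chen, Liu and Zhu \cite{CLZ} with density-dependent viscosity. To our knowledge, the question above had not been answered for any non-constant shear viscosity in the range \eqref{laws}.

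\subsection{Main result}
The answer is negative throughout this range.

\begin{theo}\label{main}
Assume \eqref{laws} and let $\eta>0$. There exist $p>2$, a time $T\in(0,\eta)$, and initial data
\[
\rho_0-1\in H^1\cap W^{1,p},\qquad u_0\in H^2\cap W^{2,p},
\]
smooth outside the origin, for which \eqref{NS} has a unique strong solution on $[0,T)$, with the following properties:
\begin{enumerate}
\item $\norm{\rho(t)-1}_{L^2\cap L^\infty}+\norm{u(t)}_{H^1}\le\eta$ for all $t<T$;
\item $u\in L^\infty((0,T),W^{1,6})$ and $\dot u\in L^\infty((0,T),L^2)\cap L^2((0,T),\dot H^1)$;
\item as $t\to T$, $\rho(t)$ converges locally uniformly in $\R^2\setminus\{0\}$ to a function that has no limit at the origin;
\item $\int_0^T\norm{\nabla u}_{L^\infty}\,dt=\infty$.
\end{enumerate}
In particular, $T$ is the maximal time of existence.
\end{theo}

\begin{rema}
\noindent
\begin{enumerate}
\item The data are small in $(L^2\cap L^\infty)\times H^1$. This is the regime in which Hoff \cite{Hoff} obtained global solutions for constant viscosity.
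\item Both bounds on $b$ are natural for this type of singularity. At $b=-1$ the amplification mechanism of Section \ref{lin} disappears. At $b=2(\vartheta-1)$, for increasing $P$, the entropy of \cite{BD} bounds $\nabla\rho$ in $L^2$. Our final density oscillates by a fixed amount at every small scale and does not obey such a bound.
\item The exponent $p$ is close to $2$. We do not treat data that are smooth at the origin, nor viscosity laws outside \eqref{laws}.
\end{enumerate}
\end{rema}

The proof starts from the key idea of \cite{Zod}, which builds on \cite{Hoff}. If the divergence of the initial stress is controlled, then $\dot u$ can be estimated without any spatial regularity of the viscosity. At each time, the momentum equation is then an elliptic system, which expresses $\nabla u$ through singular integrals of the viscosity fluctuation. In \cite{Zod} these integrals are absorbed by smallness. We use the same splitting up to the singular time, one scale at a time, and we keep their leading part.

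The density is a sum of small wave packets at the scales $e^{-n}$. A straining flow amplifies each packet. Near the time $T$, each packet increases the strain felt by the smaller ones by a factor $1+O(\ep)$, and the product of these factors diverges. The packets are tuned so that their contributions to the density at the origin do not accumulate.

Several other ingredients are borrowed. The slow variation in $\log|x|$ comes from Elgindi's blow-up for the Euler equations \cite{Elg}. The superposition of infinitely many layers is inspired by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. The packets are built from the classical Kelvin waves of a linear flow. The errors are controlled as in the nonlinear instability argument of Guo and Strauss \cite{GS}.

\subsection*{Outline of the paper}
Section \ref{ref} rewrites the system in terms of $\log\mu$. Section \ref{lin} solves the equation linearised at a linear flow and selects the profile of the packets. Section \ref{nonlin} constructs solutions with finitely many packets and passes to the limit. Two weighted estimates are proved in the appendix.

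\section{Reformulation of the system}\label{ref}
By \eqref{laws}, the numbers
\[
\nu=2+b,\qquad\kappa=\frac{2\vartheta}{\nu}
\]
are both larger than $1$. We set $\cL=\Delta+(\nu-1)\nabla\dvg$, $\cQ=\nabla\Delta^{-1}\dvg$, and
\[
w=\log\mu(\rho),\qquad f=\frac{\rho\dot u}{\mu(\rho)},\qquad\pi(w)=\frac{\rho P'(\rho)}{\vartheta\mu(\rho)},\qquad\M=2\D u+\big(b\dvg u-\pi(w)\big)I.
\]
After division of the momentum equation by $\mu$, system \eqref{NS} reads
\begin{equation}\label{sys}
\dot w=-\vartheta\dvg u,\qquad-\cL u=\M\nabla w-f.
\end{equation}
Since $\cQ\cL u=\nu\nabla\dvg u$, the field $g=\nabla w$ satisfies
\begin{equation}\label{grad}
\dot g+(\nabla u)^Tg=\frac\kappa2\cQ(\M g-f).
\end{equation}
The operators $\Delta^{-1}\dvg$ and $\nabla(-\cL)^{-1}$ are understood as convolutions with their kernels, which are smooth and homogeneous of degree $-1$. Matrices carry the operator norm.

We need the following standard facts.

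\begin{prop}\label{local}
\noindent
\begin{enumerate}
\item For data $(w,u)_{|t=0}\in H^\infty$ there is a unique maximal solution, continuous with values in $H^\infty$. The set of data whose solution exists on $[0,T]$ is open, and on this set the solution depends continuously on the data.
\item Let $q>2$ and $m\ge3$. If $\norm w_{L^\infty}+\norm{\nabla w}_{L^q}+\norm{\nabla u}_{L^\infty}\le M$ on $[0,T]$, then $\norm{(w,u)}_{H^m}$ is bounded on $[0,T]$ in terms of $M,T,q,m$ and its initial value.
\item Strong solutions are unique.
\end{enumerate}
\end{prop}

\begin{proof}
The first item is the classical local theory of symmetric hyperbolic--parabolic systems \cite{VH,Kaw}.

For the second, divide the momentum equation by $\rho$ and perform the $H^m$ energy estimate. The viscous term is coercive by Korn's inequality, because $b>-1$. We use the Kato--Ponce inequalities with the pairs of exponents $(2,\infty)$ and $(q,r)$, where $1/q+1/r=1/2$. With $Y=\norm{(w,u)}_{H^m}$, they give
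\[
\frac d{dt}Y^2+c\norm{\nabla u}_{H^m}^2\le C_M\big(Y+\norm u_{W^{m,r}}\big)\big(Y+\norm{\nabla u}_{H^m}\big).
\]
Since $\norm u_{W^{m,r}}\le\delta\norm{\nabla u}_{H^m}+C_\delta Y$ for every $\delta>0$, Gr\"onwall's lemma applies.

For the third, estimate the difference of two solutions in $L^2$. The terms $(u_1-u_2)\cdot\nabla\rho_2$ and $(\rho_1-\rho_2)\dot u_2$ are handled by H\"older's inequality and the embedding $H^1\subset L^{2p/(p-2)}$. The resulting Gr\"onwall coefficient is $C(1+\norm{\nabla u_1}_{L^\infty}+\norm{\nabla u_2}_{L^\infty}^2+\norm{\dot u_2}_{L^p}^2+\norm{\nabla\rho_2}_{L^p}^2)$, which is integrable.
\end{proof}

\section{Study of the linearised system}\label{lin}

\subsection{Waves in a linear flow}
Let $J=\diag(1,-1)$. Given continuous functions $S,D,\Sigma$ on $[0,T]$, we set $L=SJ+\frac12DI$ and $\ov\M=2SJ+\Sigma I$. Replacing $u$ by $Lx$ and $\M$ by $\ov\M$ in \eqref{grad}, and dropping $f$, leads to
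\begin{equation}\label{linear}
\dpt\ov w+Lx\cdot\nabla\ov w=\frac\kappa2\Delta^{-1}\dvg(\ov\M\nabla\ov w).
\end{equation}
For $\xi\ne0$ and $G,H\in\R$ we write
\[
\fc(\xi)=\frac{\xi_1^2-\xi_2^2}{|\xi|^2},\qquad m_G=\cosh2G+\fc\sinh2G,\qquad A=e^H\diag(e^G,e^{-G}),\qquad\fc_G(\xi)=\fc(A\xi).
\]
Direct computation gives
\begin{equation}\label{cG}
\partial_Gm_G=2\fc_Gm_G,\qquad\partial_G\fc_G=2(1-\fc_G^2).
\end{equation}
Let $\mathscr P$ be the space of real smooth functions, even in $\xi_1$ and in $\xi_2$, with compact support in $\{1<|\xi|<2,\ |\fc|<1/2\}$. For $\phi\in\mathscr P$ and $E\in\R$ we define the wave packet and its moments by
\[
\mathcal W[G,H,E;\phi](y)=e^E\int m_G^{-\kappa/2}\phi\,e^{iy\cdot A\xi}\,d\xi,\qquad\Psi_j(G)=\int\fc_G^j\,m_G^{-\kappa/2}\phi\,d\xi.
\]

\begin{prop}\label{waves}
Let $\ell>0$ and
\begin{equation}\label{GHE}
G(t)=\int_t^TS,\qquad H(t)=\frac12\int_t^TD,\qquad E(t)=-\frac\kappa2\int_t^T\Sigma.
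\end{equation}
Then $\ov w(t,x)=\mathcal W[G,H,E;\phi](x/\ell)$ solves \eqref{linear}. With $\ov V=\nabla(-\cL)^{-1}(\ov\M\nabla\ov w)$ and $\chi=1-1/\nu>0$, we have at $x=0$
\begin{equation}\label{response}
\ov w=e^E\Psi_0,\qquad\tr\ov V=-\frac{e^E}{\nu}(2S\Psi_1+\Sigma\Psi_0),\qquad\frac12\tr(J\ov V)=e^E\Big(S(\chi\Psi_2-\Psi_0)-\frac{\Sigma}{2\nu}\Psi_1\Big).
\end{equation}
If $G\ge0$, then $\ov w$ and $\ov V/|\ov\M|$ have the form $e^{E-\kappa G}\Theta(Ax/\ell)$. Here $\Theta$ stays in a bounded subset of the Schwartz space when $\phi$ stays in a bounded subset of a finite-dimensional subspace of $\mathscr P$.
\end{prop}

\begin{proof}
Let $k=A\xi/\ell$ and $\hat k=k/|k|$. Since $\dpt k=-Lk$, the phase $k\cdot x$ is transported by $Lx$. By \eqref{cG}, the amplitude $e^Em_G^{-\kappa/2}$ has logarithmic time derivative $\frac\kappa2(2S\fc_G+\Sigma)=\frac\kappa2\hat k\cdot\ov\M\hat k$. This is the symbol of the right-hand side of \eqref{linear}.

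The map $\ov w\mapsto\ov V$ has symbol $-\big((I-\chi\hat k\otimes\hat k)\ov\M\hat k\big)\otimes\hat k$. Its trace is $-(2S\fc_G+\Sigma)/\nu$. Its trace against $J$ is $-(2S+\Sigma\fc_G)+\chi\fc_G(2S\fc_G+\Sigma)$. This gives \eqref{response}.

Finally, $e^{-2G}m_G=\frac{1+\fc}2+\frac{1-\fc}2e^{-4G}\ge\frac14$ on the support of $\phi$, and $\hat k$ is the direction of $(\xi_1,e^{-2G}\xi_2)$, where $|\xi_1|\ge\frac12$. Hence $e^{\kappa G}m_G^{-\kappa/2}$ and $\hat k$ are bounded there with all their $\xi$-derivatives, uniformly in $G\ge0$.
\end{proof}

\subsection{Choice of the profile}
By \eqref{response}, the moment $\Psi_2$ amplifies the strain, while $\Psi_0$ and $\Psi_1$ change the density and the divergence. We want $\Psi_2$ to dominate. Fix once and for all $\widetilde\psi\in\mathscr P$ with $\int\widetilde\psi=1$.

\begin{lemm}\label{profile}
For every small $\sigma>0$ there is $\psi\in\mathscr P$ whose moments satisfy $\Psi_0(0)=0$ and, for all $G\ge0$,
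\[
|\Psi_0|+\Big|\Psi_1-\frac{e^{-G/\sigma}}{\kappa}\Big|+\Big|\Psi_2-\frac{e^{-G/\sigma}}{\sigma\kappa(\kappa+2)}\Big|\le C\sigma e^{-\kappa G}.
\]
The constant $C$ depends only on $\kappa$.
\end{lemm}

\begin{proof}
We have $\Psi_0(G)=(\cosh2G)^{-\kappa/2}\mathfrak p(\tanh2G)$, where $\mathfrak p(x)=\int(1+\fc x)^{-\kappa/2}\psi\,d\xi$. The image of $\psi\,d\xi$ under $\fc$ can be any density in $C_c^\infty(-\frac12,\frac12)$. If this density approximates the $j$-th derivative of the Dirac mass at $0$, then $\mathfrak p$ approximates a nonzero multiple of $x^j$ in $C^2[0,1]$. So the functions $\mathfrak p$ form a dense subspace of $C^2[0,1]$.

For $1/\sigma>\kappa+8$, the function
\[
\mathfrak p^*(x)=\sigma\Big((1-x)^{\frac14(\frac1\sigma-\kappa)}(1+x)^{-\frac14(\frac1\sigma+\kappa)}-1\Big)
\]
is in $C^2[0,1]$ and vanishes at $0$. We choose $\psi$ with $\norm{\mathfrak p-\mathfrak p^*}_{C^2}\le\sigma$ and $\mathfrak p(0)=0$. The second condition is obtained by subtracting a small multiple of $\widetilde\psi$. Then
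\[
\Psi_0(G)-\sigma e^{-G/\sigma}=(\cosh2G)^{-\kappa/2}(\mathfrak p-\mathfrak p^*-\sigma)(\tanh2G).
\]
This function and its first two derivatives are $O(\sigma e^{-\kappa G})$. We conclude with the identities $\Psi_1=-\Psi_0'/\kappa$ and $\Psi_2=(\Psi_0''+2\kappa\Psi_0)/(\kappa(\kappa+2))$, which follow from \eqref{cG}.
\end{proof}

\section{Study of the full nonlinear system}\label{nonlin}

\subsection{Preliminary}
\subsubsection{Parameters}
Set $s=\frac14\min\{1,\kappa-1\}$ and $\gamma=\kappa-2s>1$. Since $\cQ$ is an orthogonal projection,
\begin{equation}\label{gap}
\norm{\kappa\cQ-I}_{L^2\to L^2}=\max\{1,\kappa-1\}=\gamma-2s.
\end{equation}
The parameters below are chosen in the order listed, each depending on $\eta$, on the constitutive laws and on the previous ones.
\begin{enumerate}
\item A small $a\in(0,s/4)$. We put $q=2/(1-a)$, so that $a=1-2/q$.
\item A small $\sigma>0$, and the profile $\psi$ of Lemma \ref{profile}.
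\item A number $S_*\ge1$ with $|\pi|+|\pi'|\le\sigma S_*/4$ on $[-1,1]$, and the field $U(x)=S_*\zeta(|x|)Jx$. The cut-off $\zeta$ is smooth, takes values in $[0,1]$, equals $1$ near $0$ and satisfies $|r\zeta'(r)|\le\sigma$. Its support is so small that $\norm U_{H^1}\le\eta/4$.
\item A large $K$, and then a small $\ep>0$.
\item Small $T$ and $\ell$. In particular $2S_*T\le1$, $\ell\le1$, and $\zeta=1$ on $[0,\ell]$.
\end{enumerate}
Constants $C,c>0$ depend only on $\vartheta,b,a$. Constants $C_\sigma$ may also depend on $\sigma$, but not on $K$. Constants $C_*$ may depend on everything fixed in (1)--(4). None of them depends on $T$, $\ell$, or the quantities $N,\tau$ below. We freely use $C\sqrt\sigma\le a$ and $C_\sigma K\ep\le\sigma$.

\subsubsection{Approximate initial data}
Let $N\ge1$ and $\ell_n=\ell e^{-n}$. Given $\tau\in[0,1]$ and $\mathbf z=(G^n,H^n,E^n,\beta^n)_{1\le n\le N}\in\R^{4N}$, we set
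\begin{equation}\label{data}
w_n^{\rm in}(x)=\tau\ep\,\mathcal W[G^n,H^n,E^n;\psi-\beta^n\widetilde\psi](x/\ell_n),\qquad\log\mu(\rho_0)=\sum_{n=1}^Nw_n^{\rm in}.
\end{equation}
The initial velocity is the solution $u_0\in H^\infty$ of the coercive elliptic system
\begin{equation}\label{compat}
\rho_0u_0-\dvg\big(2\mu(\rho_0)\D u_0+\lambda(\rho_0)\dvg u_0\,I\big)+\nabla P(\rho_0)=U-\cL U.
\end{equation}
This is our form of the compatibility condition of \cite{Zod}. It gives $\rho_0\dot u_{|t=0}=\rho_0u_0-U+\cL U$. The solution of \eqref{NS} with these data is symmetric with respect to both axes. In particular $u^i=0$ on $\{x_i=0\}$.

\subsubsection{Decomposition of the solution}
Assume that this solution exists on $[0,T]$. For $n\le N$, let $w_n$ solve the \emph{linear} equation
\begin{equation}\label{pieces}
\dot w_n=\frac\kappa2\Delta^{-1}\dvg(\M\nabla w_n),\qquad w_n(0)=w_n^{\rm in},
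\end{equation}
where $u$ and $\M$ are those of the full solution. We solve it in the space of functions that vanish at infinity and satisfy $(1+|x|)^{2a}\nabla w_n\in L^q$. By Lemmas \ref{weight} and \ref{potential}, the right-hand side is a bounded operator on this space. Duhamel's formula along the flow therefore gives a unique solution, which depends continuously on $(\tau,\mathbf z)$. We put
\[
V_n=\nabla(-\cL)^{-1}(\M\nabla w_n),\qquad w^\sharp=w-\sum_{n=1}^Nw_n,\qquad V^\sharp=\nabla u-\sum_{n=1}^NV_n.
\]
For $1\le n\le N+1$, the background felt by the $n$-th packet is
\[
L_n(t)=V^\sharp(t,0)+\sum_{j<n}V_j(t,0),\qquad W_n(t)=w^\sharp(t,0)+\sum_{j<n}w_j(t,0).
\]
By symmetry $L_n=S_nJ+\frac12D_nI$. We set $\Sigma_n=(\nu-1)D_n-\pi(W_n)$ and $\M_n=2S_nJ+\Sigma_nI$. We define $G_n,H_n,E_n$ by \eqref{GHE}, and we write $A_n$ for the corresponding matrix $A$.

Equation \eqref{pieces} says that $\dot w_n=-\vartheta\tr V_n$. Since $u(t,0)=0$, it follows that
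\begin{equation}\label{Wn}
\dpt W_n=-\vartheta D_n.
\end{equation}

We look for a fixed point of the map
\[
\Phi(\tau,\mathbf z)=\big(G_n(0),H_n(0),E_n(0),W_n(T)\big)_{1\le n\le N}.
\]
At a fixed point, $w_n$ has the same initial value as
\[
\ov w_n(t,x)=\tau\ep\,\mathcal W\big[G_n(t),H_n(t),E_n(t);\psi-W_n(T)\widetilde\psi\big](x/\ell_n).
\]
This function solves \eqref{linear} with the coefficients $L_n,\M_n$, and has a prescribed shape at time $T$. The term $-W_n(T)\widetilde\psi$ is a feedback that keeps the final density close to $1$. We write $\ov V_n=\nabla(-\cL)^{-1}(\M_n\nabla\ov w_n)$.

\subsubsection{The admissible set}
Let $R_n(x)=\max\{|x|/\ell_n,\ell_n/|x|\}$. Let $\widetilde R_n\le R_n$ be the same quantity with $|x|$ replaced by $\max\{|x|,\ell_{N+1}\}$. We also use
\[
\omega_n(x)=\ell_n^a(1+|x|/\ell_n)^{2a},\qquad[F]_n=|F(0)|+\sup_{x\ne0}R_n(x)^{3a/4}\big|F(x)-F(0)\mathbf 1_{|x|\le\ell_n}\big|.
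\]
Let $\mathcal O$ be the set of $(\tau,\mathbf z)$ for which the solution exists on $[0,T]$ and satisfies, for all $t\in[0,T]$ and $1\le n\le N+1$,
\begin{gather}
S_n>S_*/4,\qquad|D_n|<\sqrt\sigma\,S_n,\qquad|W_n(T)|<\sigma,\qquad\norm w_{L^\infty}<\sqrt\sigma,\label{B1}\\
\sup_{x}\ \widetilde R_n^{-a/4}\Big(\frac{|\nabla u-L_n|}{S_n}+|w-W_n|\Big)<K\ep\,e^{-\gamma G_n},\label{B2}\\
\sup_{|x|\ge\ell_1}|\nabla u-\nabla U|<\sqrt\sigma\,S_*.\label{B3}
\end{gather}
By Proposition \ref{local}, $\mathcal O$ is open in $[0,1]\times\R^{4N}$ and $\Phi$ is continuous on it.

\begin{prop}\label{apriori}
The parameters can be chosen, independently of $N$, so that the following holds. If $(\tau,\mathbf z)\in\mathcal O$ and $\Phi(\tau,\mathbf z)=\mathbf z$, then $S_n\ge S_*/2$, and all upper bounds in \eqref{B1}--\eqref{B3} hold with their right-hand sides divided by $2$.
\end{prop}

\subsection{Estimates}
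This subsection proves Proposition \ref{apriori}, together with the uniform bounds needed later.

\medskip\noindent\textbf{Step 1: Pointwise bounds.}
Take $|x|=\ell_n$ in \eqref{B2}, for the indices $n$ and $n+1$. This gives $|W_n|\le1$ and
\[
|L_{n+1}-L_n|\le CK\ep\big(S_ne^{-\gamma G_n}+S_{n+1}e^{-\gamma G_{n+1}}\big).
\]
Since $\dpt G_n=-S_n$, we obtain $|\log(S_{n+1}/S_n)|+|G_{n+1}-G_n|\le CK\ep$.

Let $\sS(t,x)$ be the radial function equal to $S_n(t)$ for $|x|=\ell_n$, affine in $\log|x|$ between these radii, and constant in $x$ for $|x|\ge\ell_1$ and for $|x|\le\ell_{N+1}$. Let $\Gamma=\int_t^T\sS$. Then
\begin{equation}\label{slow}
|x||\nabla\log\sS|+|x||\nabla\Gamma|\le\sigma,\qquad\text{hence}\qquad|\log(\sS/S_n)|+|\Gamma-G_n|\le\sigma\log R_n.
\end{equation}
Comparing \eqref{B2} and \eqref{B3} at $|x|=\ell_1$ gives $|S_1-S_*|\le C\sqrt\sigma S_*$. In particular $G_1\le1$, and
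\begin{equation}\label{crude}
\sS/S_*+e^\Gamma\le C\max\{1,|x|^{-\sigma}\},\qquad G_n\le1+\sigma n.
\end{equation}
For $|x|\le\ell_1$ we use \eqref{B2} with an index $n$ such that $\widetilde R_n(x)\le e$. For $|x|\ge\ell_1$ we use \eqref{B3}. Together with \eqref{B1} and the choice of $S_*$, this yields
\begin{equation}\label{point}
|\nabla u-\zeta\sS J|+|\tfrac12\M-\zeta\sS J|\le C\sqrt\sigma\,\sS,\qquad|u|\le4\sS|x|.
\end{equation}
The last bound follows by integration along rays, using \eqref{slow}. Finally, \eqref{B1} gives
\begin{equation}\label{HE}
|\Sigma_n|\le C\sqrt\sigma\,S_n,\qquad|H_n|+|E_n|\le C\sqrt\sigma\,G_n.
\end{equation}

\medskip\noindent\textbf{Step 2: Estimates for $\dot u$.}
By Proposition \ref{waves} and \eqref{HE}, $\norm{w(0)}_{L^2}\le C_\sigma\ell$. The energy estimate for \eqref{compat} then gives $\norm{u_0-U}_{H^1}\le C_*\ell$. Hence $v=\dot u$ satisfies $\norm{v(0)}_{L^2\cap L^3}\le C_*$.

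Following \cite{Hoff,Zod}, we apply $\dpt+\dvg(\,\cdot\otimes u)$ to the momentum equation $\rho v=\dvg\Pi$, where $\Pi$ is the stress tensor. The result is $\rho\dot v=\dvg(\dot\Pi+\Pi\dvg u-\Pi(\nabla u)^T)$. The material derivative of $\nabla u$ is $\nabla v-(\nabla u)^2$. Therefore
\[
\rho\dot v=\dvg(\mathbb A\nabla v+\mathcal R),\qquad|\mathcal R|\le C_*(|\nabla u|+|\nabla u|^2),
\]
with
\[
\mathbb A\nabla v=\mu(2\D v+b\dvg v\,I)+\tfrac12\big(\dvg v\,I-(\nabla v)^T\big).
\]
We have added the last term, which is divergence free. Split a matrix $X$ into its traceless symmetric part $X^0$, its skew part $X^-$ and its trace. Then
\[
\mathbb AX:X=(2\mu-\tfrac12)|X^0|_F^2+\tfrac12|X^-|_F^2+\big((1+b)\mu+\tfrac14\big)(\tr X)^2,
\]
where $|\cdot|_F$ is the Frobenius norm. So $\mathbb A$ is uniformly positive definite, as $\frac12\le\mu\le2$. Consequently there is $q_1\in(2,3]$, depending only on $b$, such that testing with $|v|^{r-2}v$ gives
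\begin{equation}\label{hoff}
\frac d{dt}\int\rho|v|^r+c\int|v|^{r-2}|\nabla v|^2\le C\norm v_{L^r}^{r-2}\norm{\mathcal R}_{L^r}^2\qquad\text{for }2\le r\le q_1.
\end{equation}
We take $a$ so small that $q<q_1$.

By \eqref{crude} and \eqref{point}, $\norm{\nabla u}_{L^m}^m\le C_*(1+\norm{\nabla u}_{L^2}^2)$ for $2\le m\le6$. We also have
\[
\frac d{dt}\norm{\nabla u}_{L^2}^2\le C\norm{\nabla u}_{L^2}\norm{\nabla v}_{L^2}+C\norm{\nabla u}_{L^3}^3,\qquad\frac d{dt}\int\rho|u|^2=2\int\rho u\cdot v.
\]
We combine these with \eqref{hoff} for $r=2$ and apply Gr\"onwall's lemma. We then use \eqref{hoff} for $r=q_1$. We obtain
\begin{equation}\label{uniform}
\sup_{[0,T]}\Big(\norm u_{H^1\cap W^{1,6}}+\norm{\dot u}_{L^2\cap L^{q_1}}\Big)+\int_0^T\norm{\nabla\dot u}_{L^2}^2\le C_*.
\end{equation}
Integrating in time the equations for $w$, $u$ and $\norm{\nabla u}_{L^2}^2$ now gives
\begin{equation}\label{close}
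\norm{w}_{L^2}+\norm{u-U}_{L^2}\le C_*(T+\ell),\qquad\norm{\nabla u}_{L^2}^2\le\norm{\nabla u_0}_{L^2}^2+C_*\sqrt T.
\end{equation}

\medskip\noindent\textbf{Step 3: A weighted estimate for the linear equation.}
Let $\omega$ be $1$ or one of the $\omega_n$, and let $\Omega=e^{\gamma\Gamma}\omega$. Let $z$, with $\Omega z\in L^\infty_tL^q$, solve
\begin{equation}\label{zeq}
\dot z+(\na u)^Tz=\frac\kappa2\cQ(\M z)+F,\qquad z(0)=0.
\end{equation}
We claim that
\begin{equation}\label{prop}
\norm{\Omega z(t)}_{L^q}\le\int_0^t\norm{\Omega F}_{L^q}.
\end{equation}
Write the equation as $\dot z=(\kappa\cQ-I)(\frac12\M z)+(\frac12\M-(\nabla u)^T)z+F$. Put $Y=\sS^{1/q}\Omega z$ and $\Omega'=\sS^{1/q-1}\Omega$. By \eqref{slow}, both $|x||\nabla\log\Omega|$ and $|x||\nabla\log\Omega'|$ are at most $3a$. Thus \eqref{point} gives $\dot\Omega/\Omega\le(-\gamma+12a)\sS$, and
\begin{align*}
\frac1q\frac d{dt}\norm{\Omega z}_{L^q}^q\le{}&(-\gamma+12a+C\sqrt\sigma)\norm Y_{L^q}^q+\norm{\Omega z}_{L^q}^{q-1}\norm{\Omega F}_{L^q}\\
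&+\int|Y|^{q-2}Y\cdot\Omega'(\kappa\cQ-I)\Big(\frac1{\Omega'}\frac{\M}{2\sS}Y\Big).
\end{align*}
Here $|\M|/(2\sS)\le1+C\sqrt\sigma$. By \eqref{gap} and the Riesz--Thorin theorem, the norm of $\kappa\cQ-I$ on $L^q$ is at most $\gamma-2s+o(1)$ as $a\to0$. By Lemma \ref{weight}, the same is true after conjugation by $\Omega'$. So for small $a$, and then small $\sigma$, the first and last terms have a non-positive sum. This proves \eqref{prop}.

\medskip\noindent\textbf{Step 4: Estimates for the packets.}
Let $\ov g_n=\nabla\ov w_n$. The field $z_n=\nabla w_n-\ov g_n$ solves \eqref{zeq} with
\[
F_n=-(u-L_nx)\cdot\nabla\ov g_n-(\nabla u-L_n)^T\ov g_n+\frac\kappa2\cQ\big((\M-\M_n)\ov g_n\big).
\]
Set $\delta_n=K\ep S_ne^{-\gamma G_n}R_n^{a/4}$. By \eqref{B2}, $|\nabla u-L_n|+|\M-\M_n|\le C\delta_n$. Since $u^i$ vanishes on $\{x_i=0\}$, integration in $x_i$ gives
\[
|(u-L_nx)^i|\le C|x_i|\,\delta_n.
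\]
Here we use that multiplying $x_i$ by $\theta\in(0,1)$ multiplies $R_n$ by at most $1/\theta$. The factor $x_i$ matters because $x_i\partial_i$ commutes with the dilation $A_n$. Indeed, by Proposition \ref{waves} and \eqref{HE},
\begin{equation}\label{bn}
|\ov g_n|+\sum_i|x_i\partial_i\ov g_n|\le B_n:=C_\sigma\tau\ep\,\ell_n^{-1}e^{-(\kappa-1-C\sqrt\sigma)G_n}(1+|y|)^{-3},\qquad y=\frac{A_nx}{\ell_n}.
\end{equation}
We have $|A_n^{\pm1}|\le e^{(1+C\sqrt\sigma)G_n}$ and $\det A_n=e^{2H_n}$. In particular $R_n(x)\le e^{(1+C\sqrt\sigma)G_n}\max\{|y|,|y|^{-1}\}$. Changing variables, and using $\kappa-1\ge4s$ and $3aq<2$, we get
\begin{equation}\label{Bn}
\norm{\ell_n^aR_n^{3a}B_n}_{L^q}\le C_\sigma\tau\ep\,e^{-sG_n}.
\end{equation}
Let $\Omega_n=e^{\gamma\Gamma}\omega_n$. By \eqref{slow}, $\Omega_n\delta_n\le CK\ep S_n\ell_n^aR_n^{3a}$. With Lemma \ref{weight} for $\cQ$, we deduce
\begin{equation}\label{source}
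\norm{\Omega_nF_n}_{L^q}+\norm{\Omega_n(\M-\M_n)\ov g_n}_{L^q}\le C_\sigma K\tau\ep^2S_ne^{-sG_n}.
\end{equation}
Since $\int_0^TS_ne^{-sG_n}\le1/s$, estimate \eqref{prop} yields
\begin{equation}\label{zn}
\norm{\Omega_nz_n}_{L^q}\le C_\sigma K\tau\ep^2,\qquad\text{and so}\qquad\norm{\omega_n\nabla w_n}_{L^q}\le C_\sigma.
\end{equation}

Now $w_n-\ov w_n=\Delta^{-1}\dvg z_n$ and $V_n-\ov V_n=\nabla(-\cL)^{-1}(\M z_n+(\M-\M_n)\ov g_n)$. By \eqref{slow} and \eqref{point}, $|\M|\le CS_nR_n^\sigma$ and $\Omega_n\ge e^{\gamma G_n}\omega_nR_n^{-\gamma\sigma}$. Lemma \ref{potential}, \eqref{source} and \eqref{zn} therefore give
\begin{equation}\label{error}
[w_n-\ov w_n]_n+S_n^{-1}[V_n-\ov V_n]_n\le C_\sigma K\tau\ep^2e^{-\gamma G_n}.
\end{equation}
For a Schwartz function $\Theta$ we have $[\Theta(A_n\,\cdot/\ell_n)]_n\le C_\Theta\max\{|A_n|,|A_n^{-1}|\}^{3a/4}$. Since $\kappa-\gamma=2s>a+C\sqrt\sigma$, Proposition \ref{waves} and \eqref{error} imply
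\begin{equation}\label{layer}
[w_n]_n+S_n^{-1}[V_n]_n\le C_\sigma\tau\ep\,e^{-\gamma G_n}.
\end{equation}
The constant does not depend on $K$, because $K\ep\le1$.

\medskip\noindent\textbf{Step 5: The remainder, and improvement of \eqref{B2}--\eqref{B3}.}
The field $g^\sharp=\nabla w^\sharp$ solves \eqref{zeq} with $F=-\frac\kappa2\cQ f$. We apply \eqref{prop} with $\omega=1$. By \eqref{crude}, \eqref{uniform} and H\"older's inequality, for small $\sigma$,
\begin{equation}\label{sharp}
\norm{g^\sharp}_{L^q}\le C\int_0^T\norm{e^{\gamma\Gamma}f}_{L^q}\le C_*.
\end{equation}
Let $q_2\in(2,q)$ be given by $1-2/q_2=a/2$. By \eqref{crude}, $\M g^\sharp-f$ is bounded in $L^{q_2}+L^q$. By \eqref{sys}, so is $\nabla V^\sharp=\nabla^2(-\cL)^{-1}(\M g^\sharp-f)$. Morrey's inequality gives
\begin{equation}\label{holder}
|V^\sharp(x)-V^\sharp(x')|+|w^\sharp(x)-w^\sharp(x')|\le C_*|x-x'|^{a/2}\qquad\text{for }|x-x'|\le1.
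\end{equation}
Next, \eqref{layer} and $S_n\le2S_*e^{\sigma n}$ give
\begin{equation}\label{tail}
\sum_{n=1}^N\big(|w_n(x)|+S_*^{-1}|V_n(x)|\big)\le C_\sigma\ep\,(\ell/|x|)^{a/2}.
\end{equation}
We mollify $V^\sharp-\nabla U=\nabla(u-U)-\sum V_n$ and $w^\sharp=w-\sum w_n$ at a scale $\delta\le1$. By \eqref{close}, \eqref{holder} and \eqref{tail},
\[
\norm{V^\sharp-\nabla U}_{L^\infty}+\norm{w^\sharp}_{L^\infty}\le C_*\big(\delta^{a/2}+\delta^{-2}(T+\ell)+(\ell/\delta)^{a/2}\big).
\]
Choosing $\delta$ small, and then $T$ and $\ell$ small, we obtain
\begin{equation}\label{outer}
\norm{V^\sharp-\nabla U}_{L^\infty}+\norm{w^\sharp}_{L^\infty}\le\ep.
\end{equation}
Together with \eqref{tail}, this improves \eqref{B3}. It also gives $|w|\le C_\sigma\ep$ for $|x|\ge\ell_1$.

To improve \eqref{B2}, we write
\[
\nabla u(x)-L_n=V^\sharp(x)-V^\sharp(0)+\sum_{j=1}^N\big(V_j(x)-V_j(0)\mathbf 1_{j<n}\big).
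\]
By \eqref{holder}, \eqref{outer} and \eqref{crude}, for small $\ell$,
\[
|V^\sharp(x)-V^\sharp(0)|\le C_*|x|^{a/4}\le C_*(\ell_n\widetilde R_n)^{a/4}\le\ep S_ne^{-\gamma G_n}\widetilde R_n^{a/4}.
\]
Let $\mathcal I$ be the set of $j\le N$ such that $\mathbf 1_{|x|\le\ell_j}\ne\mathbf 1_{j<n}$. Such indices satisfy $e^{|j-n|}\le\widetilde R_n(x)$. For every $j$ we have $e^{|j-n|}\le\widetilde R_j\widetilde R_n$. By \eqref{layer} and \eqref{slow}, the sum over $j$ is bounded by
\[
C_\sigma\ep S_ne^{-\gamma G_n}\sum_{j=1}^Ne^{(1+\gamma)\sigma|j-n|}\big(\widetilde R_j^{-3a/4}+\mathbf 1_{j\in\mathcal I}\big)\le C_\sigma\ep S_ne^{-\gamma G_n}\widetilde R_n^{(1+\gamma)\sigma}(1+\log\widetilde R_n).
\]
The same argument applies to $w-W_n$. So \eqref{B2} holds with $K$ replaced by a constant $C_\sigma$. We fix $K$ larger than twice this constant.

\medskip\noindent\textbf{Step 6: From one scale to the next, and improvement of \eqref{B1}.}
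In this step the constants in $O(\cdot)$ do not depend on $\sigma$. We set
\[
\ep'=\tau\ep,\qquad c_0=\frac{\chi}{\kappa(\kappa+2)},\qquad h_n=\frac1\sigma e^{E_n-G_n/\sigma},\qquad k_n=e^{-G_n}\mathbf 1_{G_n>\sigma}.
\]
By \eqref{HE}, we have $\sigma^{-1}e^{-2G_n/\sigma}\le h_n\le\sigma^{-1}e^{-G_n}$ and $e^{E_n-\kappa G_n}\le e^{-G_n}\le h_n+k_n$.

We compute $L_{n+1}-L_n=V_n(t,0)$ and $W_{n+1}-W_n=w_n(t,0)$ from \eqref{response} and Lemma \ref{profile}. The feedback term contributes $O(\sigma e^{-\kappa G_n})$ to each moment, because $|W_n(T)|<\sigma$. The error \eqref{error} is at most $\sigma\ep'e^{-G_n}$. Using also $|\Sigma_n|\le S_n$, we find, for $n\le N$,
\begin{align}
S_{n+1}-S_n&=\ep'S_n\big(c_0h_n+O(\sigma h_n+\sigma k_n)\big),\label{recS}\\
D_{n+1}-D_n&=\ep'S_n\,O(\sigma h_n+\sigma k_n),\label{recD}\\
W_{n+1}-W_n&=\ep'\,O(\sigma e^{-G_n}).\label{recW}
\end{align}
We integrate \eqref{recS} over $(t,T)$, taking $G_n$ as the variable. For small $\sigma$ this gives the basic inequality
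\begin{equation}\label{gain}
G_{n+1}-G_n\ge\ep'\Big(\frac{c_0}4\big(1-e^{-2G_n/\sigma}\big)-C\sigma\mathbf 1_{G_n>\sigma}\Big)\ge c\,\ep'\min\{1,G_n/\sigma\}.
\end{equation}
In particular $G_n$ is non-decreasing in $n$, and $\sum_n\ep'k_n\le C$.

By \eqref{outer}, $|L_1-S_*J|+|W_1|\le\ep$. By \eqref{recS}, $S_{n+1}\ge(1-C\sigma\ep'k_n)S_n$. Hence $S_n\ge(1-C\sigma)S_1\ge S_*/2$. For $y_n=|D_n|/S_n$, equations \eqref{recS} and \eqref{recD} give
\[
y_{n+1}\le\frac{y_n+C\sigma\ep'h_n}{1+\frac12c_0\ep'h_n}+C\sigma\ep'k_n\le\max\{y_n,2C\sigma/c_0\}+C\sigma\ep'k_n.
\]
Therefore $|D_n|\le C\sigma S_n$.

At $t=T$ we have $G_n=E_n=0$. Since $\int\psi=0$ and $\int\widetilde\psi=1$, estimate \eqref{error} gives
\[
|W_{n+1}(T)-(1-\ep')W_n(T)|\le C_\sigma K\ep\ep'.
\]
By induction,
\begin{equation}\label{final}
|W_n(T)|\le C_\sigma K\ep\le\sigma/2.
\end{equation}

It remains to bound $w$. If $G_n(t)\le1$, then \eqref{Wn} gives $|W_n(t)|\le|W_n(T)|+\vartheta\int_t^T|D_n|\le C\sigma$. Otherwise, let $n_0<n$ be the last index with $G_{n_0}(t)\le1$. It exists because $G_1\le1$. By \eqref{recW},
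\[
|W_n(t)-W_{n_0}(t)|\le C\sigma\Big(\ep'+\sum_j\ep'k_j\Big)\le C\sigma.
\]
Using \eqref{B2} for $|x|\le\ell_1$ and Step 5 for $|x|\ge\ell_1$, we conclude that
\begin{equation}\label{density}
\norm w_{L^\infty}\le C\sigma.
\end{equation}
For small $\sigma$, all of \eqref{B1} is improved. This proves Proposition \ref{apriori}.\qed

\subsection{Implementation of the fixed-point argument}

\begin{prop}\label{fixed}
If $T$ and $\ell$ are small enough, then for every $N$ there is $\mathbf z$ such that $(1,\mathbf z)\in\mathcal O$ and $\Phi(1,\mathbf z)=\mathbf z$.
\end{prop}

\begin{proof}
We first show that $Z=\{(\tau,\mathbf z)\in\mathcal O:\Phi(\tau,\mathbf z)=\mathbf z\}$ is compact. It is bounded by \eqref{B1}, \eqref{crude} and \eqref{HE}. For fixed $N$, estimates \eqref{point}, \eqref{zn} and \eqref{sharp} bound $\norm{\nabla u}_{L^\infty}+\norm{\nabla w}_{L^q}$ uniformly on $Z$. By Proposition \ref{local}, the corresponding solutions are bounded in every $H^m$ on $[0,T]$. So the solution associated with a limit point of $Z$ exists on $[0,T]$. By continuity it satisfies the improved inequalities of Proposition \ref{apriori}. Hence the limit point lies in $\mathcal O$, and so in $Z$.

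For $\tau=0$ the data are $(1,U)$, whatever $\mathbf z$ is. The solution is smooth on a time interval independent of $N$ and $\ell$, and $L_n=\nabla u(t,0)$, $W_n=w(t,0)$. Thus \eqref{B1} and \eqref{B3} hold for small $T$. Condition \eqref{B2} holds for small $\ell$, since
\[
|\nabla u-L_n|+|w-W_n|\le C_*\min\{1,|x|\}\le C_*(\ell\widetilde R_n)^{a/4}.
\]
So $\{0\}\times\R^{4N}\subset\mathcal O$, and $\Phi(0,\cdot)$ is constant. Its fixed-point index is $1$. Since $Z$ is compact, the general homotopy invariance of the index \cite{GD} shows that $\Phi(1,\cdot)$ has index $1$ on $\{\mathbf z:(1,\mathbf z)\in\mathcal O\}$. Hence it has a fixed point there.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $(w^N,u^N)$ be the solution given by Proposition \ref{fixed}. From now on $\tau=1$ and all parameters are fixed. We omit the index $N$ in estimates that are uniform in $N$.

\medskip\noindent\textbf{Step 1: Uniform regularity before time $T$.}
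Let $t\le T'<T$. We have $G_1(t)\ge S_*(T-T')/2$. By \eqref{gain}, $G_n(t)$ grows geometrically in $n$ until it reaches $\sigma$, and then by at least $c\ep$ at each step. Hence
\begin{equation}\label{lineargrowth}
G_n(t)\ge c\ep n-C(T')\qquad\text{for }n\le N+1.
\end{equation}
By \eqref{recS}, $S_{n+1}\le(1+C_\sigma\ep e^{-G_n})S_n$. So $S_n$ is bounded on $[0,T']$, uniformly in $n$ and $N$. By \eqref{point}, so is $\norm{\nabla u}_{L^\infty}$.

Choose $p\in(2,q)$ with $1-2/p<sc\ep$, where $c$ is the constant in \eqref{lineargrowth}. By \eqref{bn}, for $2\le r\le p$,
\[
\norm{\nabla w(0)}_{L^r}\le\sum_{n=1}^N\norm{\ov g_n(0)}_{L^r}\le C_\sigma\sum_{n=1}^N\ell_n^{2/r-1}e^{-sG_n(0)}.
\]
This is bounded independently of $N$. By \eqref{grad}, \eqref{uniform} and Gr\"onwall's lemma, $\nabla w$ is bounded in $L^\infty((0,T'),L^2\cap L^p)$. By \eqref{sys} and \eqref{uniform}, the same holds for $\nabla^2u$, $\dpt u$ and $\dpt w$.

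\medskip\noindent\textbf{Step 2: Passage to the limit.}
Along a subsequence, $(w^N,u^N,\nabla u^N)$ converges locally uniformly on $[0,T)\times\R^2$. The limit gives a strong solution on $[0,T)$, whose data have the stated Sobolev regularity. It is unique by Proposition \ref{local}. For small $\sigma$, $T$ and $\ell$, properties (1) and (2) follow from \eqref{density}, \eqref{close} and \eqref{uniform}.

By \eqref{crude}, $|A_n(0)^{\pm1}|\le Ce^{2\sigma n}$. The Schwartz decay in \eqref{data} then bounds all derivatives of $w^N(0)$ away from the origin, uniformly in $N$. So $\rho_0$ is smooth there, and so is $u_0$, by elliptic regularity in \eqref{compat}.

On a compact set $\mathcal K\subset\R^2\setminus\{0\}$ we have $\omega_n\ge c(\mathcal K)\ell_n^{-a}$. Thus \eqref{zn} and \eqref{sharp} bound $\nabla w^N$ in $L^\infty((0,T),L^q(\mathcal K))$. By \eqref{sys} and \eqref{uniform}, $\dpt w^N$ is bounded in the same space. Hence the convergence of $w^N$ is locally uniform on $[0,T]\times(\R^2\setminus\{0\})$, and the limit $w$ is continuous there.

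\medskip\noindent\textbf{Step 3: The discontinuity at time $T$.}
Let $\varphi(y)=\int\psi\,e^{iy\cdot\xi}\,d\xi$. Since $\varphi(0)=0$, the series
\[
\Lambda(y)=\sum_{j\in\mathbb Z}\varphi(e^jy)
\]
converges boundedly. Away from $\xi=0$, its Fourier transform is a sum of dilates of $\psi\ne0$ with disjoint supports. So $\Lambda$ is not constant. We fix $y,y'\ne0$, depending only on $\psi$, such that $\theta=|\Lambda(y)-\Lambda(y')|>0$.

By \eqref{error} and \eqref{final},
\[
\big[w_j(T)-\ep\varphi(\cdot/\ell_j)\big]_j\le C_\sigma K\ep^2.
\]
We sum over $j$ and use \eqref{holder}. For large $n$ and all $N$,
\[
\Big|w^N(T,\ell_ny)-w^N(T,\ell_ny')-\ep\sum_{j=1}^N\big(\varphi(e^{j-n}y)-\varphi(e^{j-n}y')\big)\Big|\le C_\sigma K\ep^2+C_*\ell_n^{a/2}.
\]
The number $\theta$ does not depend on $\ep$, so we may assume that $C_\sigma K\ep\le\theta/2$. Letting $N\to\infty$ and then $n\to\infty$, we get
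\[
\liminf_{n\to\infty}|w(T,\ell_ny)-w(T,\ell_ny')|\ge\ep\theta/2.
\]
This proves (3). The density of a strong solution is continuous, so the solution cannot be extended beyond $T$.

Finally, if $\int_0^T\norm{\nabla u}_{L^\infty}$ were finite, then \eqref{grad} and \eqref{uniform} would bound $\nabla w$ in $L^\infty((0,T),L^p)$. Then $w(T)$ would be H\"older continuous, contradicting (3). This proves (4) and completes the proof.\qed

\appendix
\section{Weighted estimates for singular integrals}

\begin{lemm}\label{weight}
Let $\mathcal T$ be a Fourier multiplier on $\R^2$ whose symbol is smooth and homogeneous of degree $0$. Let $\Omega>0$ be radial and locally Lipschitz outside $0$, with $|x||\nabla\log\Omega|\le\theta\le\frac14$. Then, for $2\le q\le3$,
\[
\norm{\Omega\mathcal T\Omega^{-1}}_{L^q\to L^q}\le\norm{\mathcal T}_{L^q\to L^q}+C\theta,
\]
where $C$ depends only on $\mathcal T$.
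\end{lemm}

\begin{proof}
Let $\varrho=\max\{|x|/|y|,|y|/|x|\}$. By convexity,
\[
|\Omega(x)/\Omega(y)-1|\le\varrho^\theta-1\le4\theta(\varrho^{1/4}-1).
\]
So the kernel of $\Omega\mathcal T\Omega^{-1}-\mathcal T$ is bounded by $C\theta\,\mathsf h(x,y)$, where $\mathsf h=|x-y|^{-2}(\varrho^{1/4}-1)$. The kernel $\mathsf h$ is symmetric, rotation invariant and homogeneous of degree $-2$. Its singularity on the diagonal is integrable. Hence $\int\mathsf h(x,y)|y|^{-\beta}\,dy=C_\beta|x|^{-\beta}$ for $\frac14<\beta<\frac74$. Schur's test, with $\beta=2/q$ and $\beta=2-2/q$, gives the result.
\end{proof}

\begin{lemm}\label{potential}
Let $\mathsf k$ be smooth on $\R^2\setminus\{0\}$ and homogeneous of degree $-1$, and let $a=1-2/q\in(0,1)$. With the notation of Section \ref{nonlin},
\[
[\mathsf k*\Theta]_n\le C\norm{\omega_nR_n^{-a/4}\Theta}_{L^q},
\]
where $C$ depends only on $\mathsf k$ and $q$. If the right-hand side is finite, $\mathsf k*\Theta$ is continuous.
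\end{lemm}

\begin{proof}
By scaling, we may assume that $\ell_n=1$ and that the norm on the right equals $1$. For dyadic $r$, let $\Theta_r$ be the restriction of $\Theta$ to $\{r\le|y|<2r\}$. Then
\[
M_r:=r^a\norm{\Theta_r}_{L^q}\le C\min\{r,1/r\}^{3a/4}.
\]
Since $q>2$, the function $\mathsf k*\Theta_r$ is continuous, and H\"older's inequality gives
\[
|\mathsf k*\Theta_r(x)|\le CM_r\min\{1,r/|x|\},\qquad|\mathsf k*\Theta_r(x)-\mathsf k*\Theta_r(0)|\le CM_r\min\{1,|x|/r\}.
\]
We sum over $r$, using the first bound for $x=0$ and for $|x|>1$, and the second for $|x|\le1$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BD} D. Bresch and B. Desjardins, Some diffusive capillary models of Korteweg type, \emph{C. R. M\'ecanique} 332 (2004).
\bibitem{BVY} D. Bresch, A. Vasseur and C. Yu, Global existence of entropy-weak solutions to the compressible Navier--Stokes equations with non-linear density dependent viscosities, \emph{J. Eur. Math. Soc.} 24 (2022).
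\bibitem{CLZ} G.-Q. Chen, L. Liu and S. Zhu, Development of implosions of solutions to the three-dimensional degenerate compressible Navier--Stokes equations, arXiv:2603.10141.
\bibitem{CZZ} G.-Q. Chen, J. Zhang and S. Zhu, Global regular solutions of the compressible Navier--Stokes equations with nonlinear density-dependent viscosities and large initial data of spherical symmetry, arXiv:2605.17121.
\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$, arXiv:2308.12197.
\bibitem{Dan} R. Danchin, On the solvability of the compressible Navier--Stokes system in bounded domains, \emph{Nonlinearity} 23 (2010).
\bibitem{Des} B. Desjardins, Regularity of weak solutions of the compressible isentropic Navier--Stokes equations, \emph{Comm. Partial Differential Equations} 22 (1997).
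\bibitem{Elg} T. M. Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$, \emph{Ann. of Math.} 194 (2021).
\bibitem{FWZ} E. Feireisl, H. Wen and C. Zhu, On Nash's conjecture for models of viscous, compressible, and heat conducting fluids, \emph{Math. Ann.} 390 (2024).
\bibitem{GD} A. Granas and J. Dugundji, \emph{Fixed Point Theory}, Springer, 2003.
\bibitem{GS} Y. Guo and W. Strauss, Instability of periodic BGK equilibria, \emph{Comm. Pure Appl. Math.} 48 (1995).
\bibitem{Hoff} D. Hoff, Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data, \emph{J. Differential Equations} 120 (1995).
\bibitem{HL} X. Huang and J. Li, Existence and blowup behavior of global strong solutions to the two-dimensional barotropic compressible Navier--Stokes system with vacuum and large initial data, \emph{J. Math. Pures Appl.} 106 (2016).
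\bibitem{HLX} X. Huang, J. Li and Z. Xin, Blowup criterion for viscous baratropic flows with vacuum states, \emph{Comm. Math. Phys.} 301 (2011).
\bibitem{Kaw} S. Kawashima, \emph{Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics}, thesis, Kyoto University, 1984.
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On the implosion of a compressible fluid II: singularity formation, \emph{Ann. of Math.} 196 (2022).
\bibitem{Nash} J. Nash, Continuity of solutions of parabolic and elliptic equations, \emph{Amer. J. Math.} 80 (1958).
\bibitem{SWZ} Y. Sun, C. Wang and Z. Zhang, A Beale--Kato--Majda blow-up criterion for the 3-D compressible Navier--Stokes equations, \emph{J. Math. Pures Appl.} 95 (2011).
\bibitem{SZ} Y. Sun and Z. Zhang, A blow-up criterion of strong solutions to the 2D compressible Navier--Stokes equations, \emph{Sci. China Math.} 54 (2011).
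\bibitem{VK} V. A. Vaigant and A. V. Kazhikhov, On existence of global solutions to the two-dimensional Navier--Stokes equations for a compressible viscous fluid, \emph{Siberian Math. J.} 36 (1995).
\bibitem{VH} A. I. Vol'pert and S. I. Hudjaev, On the Cauchy problem for composite systems of nonlinear differential equations, \emph{Math. USSR Sb.} 16 (1972).
\bibitem{Xin} Z. Xin, Blowup of smooth solutions to the compressible Navier--Stokes equation with compact density, \emph{Comm. Pure Appl. Math.} 51 (1998).
\bibitem{Zod} S. M. Zodji, A well-posedness result for the compressible two-fluid model with density-dependent viscosity, arXiv:2310.12525.
\end{thebibliography}

\end{document}
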